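\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cy}{\mathfrak{c}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Canonical neighborhoods with polynomial error]{Canonical neighborhoods with polynomial error for mean convex flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The high curvature regions of a mean convex mean curvature flow are modelled on ancient noncollapsed flows, and these have now been classified. The description is qualitative, and its error can decay as slowly as $1/\log H$. We prove a quantitative version in all dimensions. In a convex noncollapsed flow, every point of large curvature $H$ has a neighborhood that is $H^{-\delta}$-close to an ancient oval or a round sphere. For general mean convex flows, at all times, the same holds with an explicit finite dimensional family of rotationally symmetric models. With models that start from algebraic hypersurfaces of higher degree, the error becomes smaller than any prescribed power of $1/H$. The main tool is a Schauder type estimate for the difference of two arrival times, which holds on full balls, including all tips and singular points.
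\end{abstract}

\maketitle

\section{Introduction}

Let $K_0\subset\R^{n+1}$, where $n\geq 2$, be a compact smooth domain whose boundary has positive mean curvature, and let $K_t$ be its level set flow. The whole evolution is encoded in the arrival time
\begin{equation}
T(X)=\sup\{t : X\in K_t\}.
\end{equation}
We have $|DT|=1/H$ at regular points, and we set $H=\infty$ at singular points. For some $\alpha>0$ the flow is $\alpha$-noncollapsed, meaning that each boundary point admits interior and exterior tangent balls of radius $\alpha/H$, see \cite{An,HK1}. By work of White \cite{W1,W2} and Haslhofer-Kleiner \cite{HK1}, all blowup limits are convex ancient noncollapsed flows.

The classification of these limits was the goal of a long program. It began with the theorems of Angenent-Daskalopoulos-Sesum on ovals \cite{ADS1,ADS2} and of Brendle-Choi on the bowl \cite{BC}. In $\R^4$ it was completed by Choi-Haslhofer \cite{CH}, following \cite{CHH1,CDDHS} and the profile estimates that Choi-Haslhofer-Hershkovits developed for this purpose in \cite{CHH2}. The general case is due to Bamler-Lai \cite{BL1,BL2}, see also \cite{CDZ}. The outcome is the following theorem, where an ancient oval is a compact ancient noncollapsed flow other than the round sphere.

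\begin{theorem}[{canonical neighborhoods \cite{W2,HK1,BL2}}]\label{thm_old}
For every $\eps>0$ there is a constant $A=A(\eps,n,\alpha)$ such that near any regular point $X$ with $T(X)H(X)^2\geq A$ the flow, rescaled by $H(X)$, is $\eps$-close to an ancient noncollapsed flow. Up to a Euclidean factor, the latter is a round sphere, an ancient oval, a bowl, or one of the entire translators from \cite{HIMW}.
\end{theorem}

This theorem comes from a compactness argument, and it does not say how fast $\eps$ decays as the curvature grows. One cannot expect to read off a good rate from the classification, since the models approach their asymptotic cylinders only logarithmically, and since they degenerate to each other in many ways. In this paper we prove canonical neighborhood theorems with polynomial error. Throughout, we set
\begin{equation}
\delta_n=(2n+1)^{-n}.
\end{equation}
Our first result is a finite time version of the classification of ancient noncollapsed flows.

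\begin{theorem}[approximation by ancient ovals]\label{thm_oval}
There are constants $c>0$ and $C<\infty$, depending only on $n$ and $\alpha$, with the following property. Suppose that $K_0$ is convex and $\alpha$-noncollapsed. Let $X$ be a point with arrival time $t>0$, and let $\rho>0$ satisfy $H(X)^{-1}\leq\rho\leq c\sqrt t$. Then there is an ancient oval or a round shrinking sphere whose arrival time $T'$ satisfies
\begin{equation}
\rho^{-2}\sup_{B_\rho(X)}|T-T'|\leq C\big(\rho/\sqrt t\,\big)^{\delta_n}.
\end{equation}
\end{theorem}

For $\rho=1/H(X)$ this bounds the distance between the two rescaled flows by $C(tH^2)^{-\delta_n/2}$. By interpolation, they are then also close in every $C^\ell$-norm near $X$, with any smaller exponent. Translators and cylinders do not have to be listed, since they are limits of ovals. We have made no attempt to optimize $\delta_n$.\\

Without convexity, Theorem \ref{thm_oval} is false, even if all ancient noncollapsed flows are admitted as models. Indeed, these are convex, whereas at the waist of a nondegenerate neckpinch the smallest principal curvature is comparable to $-H/\log H$, see \cite{SX}. We show that finitely many additional parameters remove this obstruction. Given $0\leq k\leq n-1$, we write $m=n-k$ and $X=(x,z)\in\R^k\times\R^{m+1}$, and set
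\begin{equation}
\cy(x,z)=\frac{|z|^2}{2m}.
\end{equation}
Let $N\geq 2$ be an integer, let $\gamma>0$ be small, and let $q$ be a polynomial on $\R^{n+1}$ of degree at most $N$, whose coefficients are bounded by $\gamma$. We will see that
\begin{equation}\label{model}
K^q=\big\{\cy\leq 2\big\}\cap\big\{\cy+q+\gamma^2|x|^{2N+2}\leq 1\big\}
\end{equation}
is a smooth compact mean convex domain. By an \emph{$(N,\gamma)$-model} we mean the flow of such a domain, for any $k$, up to rigid motion, time shift and parabolic dilation. We call the model \emph{symmetric} if $q$ depends only on $x$. For fixed $N$ and $\gamma$ the models form a finite dimensional family. Our main result is:

\begin{theorem}[approximation by algebraic models]\label{thm_alg}
For every $j>0$ there is an integer $N=N(n,j)$, and for all $\alpha>0$ and $\Lambda_0<\infty$ there are constants $\gamma,c>0$ and $C<\infty$, depending only on $n,j,\alpha,\Lambda_0$, with the following property. Suppose that $K_0$ is $\alpha$-noncollapsed and that $\partial K_0$ has entropy at most $\Lambda_0$. Let $X$ be a point with arrival time $t>0$, and let $\rho>0$ satisfy $H(X)^{-1}\leq\rho\leq c\sqrt t$. Then there is an $(N,\gamma)$-model whose arrival time $T'$ satisfies
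\begin{equation}
\rho^{-2}\sup_{B_\rho(X)}|T-T'|\leq C\big(\rho/\sqrt t\,\big)^{j}.
\end{equation}
For $j=\delta_n$ one can take $N=2$, and the model can be chosen symmetric.
\end{theorem}

Every compact smooth domain with $H>0$ satisfies the hypotheses for some $\alpha$ and $\Lambda_0$. Nothing is assumed about the singularities. The ball $B_\rho(X)$ may contain degenerate or nonisolated singular points of several types, and the estimate holds both before and after the time $t$. The proof does not use the classification of ancient flows. At a singular point one model works for all radii, which gives a substitute for Taylor's theorem, although $T$ is in general not of class $C^2$:

\begin{corollary}[osculation at singular points]\label{cor_sing}
Let $X$ be a singular point of a compact mean convex flow, and let $j>0$. Then there is a model whose arrival time satisfies $T(Y)-T'(Y)=O(|Y-X|^{2+j})$ as $Y\to X$.
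\end{corollary}

Let us mention the closest earlier work. The {\L}ojasiewicz inequality of Colding-Minicozzi \cite{CM2} controls the distance to a cylinder by a negative power of the logarithm of the scale. The neck improvement theorem of Brendle-Choi \cite{BC} gains a power of the scale for the rotational symmetry of a neck. At a fixed cylindrical singularity, Sun-Xue \cite{SX} and Sun-Wang-Xue \cite{SWX} derived normal forms, with exponential errors in the fully degenerate case. Building on these, Fang-Han-Wang \cite{FHW} determined the behavior of the arrival time near neck singularities. Finally, Bamler-Lai \cite{BL2} control exponentially small differences between two ancient cylindrical flows by their leading mode condition, which treats the cylindrical regions and the bowl regions separately.\\

We now outline the proofs. The central step is to compare two flows with each other, rather than with the cylinder, so that the logarithmic terms cancel. For the semilinear heat equation this idea appears in work of Fermanian Kammerer-Zaag \cite{FZ}. Suppose that two arrival times are close to the same cylinder. Away from the axis, their difference almost solves a heat equation. The thin tube around the axis, however, contains tips, collars and further singularities of unknown geometry. In Section \ref{sec_axis} we show that the difference inside the tube is determined by its values on the boundary of the tube, up to an error that is small \emph{relative to the difference itself}. For this we replace one flow by a parallel flow, as in Caffarelli's work on free boundaries \cite{Ca}. The resulting gain is largest where the curvature is large, and it absorbs the error from localizing. No profile estimates are needed.

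In Section \ref{sec_diff} we deduce a Schauder type estimate by the scaling method of Simon \cite{Si}. It says that the difference decays to any given order along a range of cylindrical scales, provided that finitely many moments vanish at the smallest of these scales. In Section \ref{sec_scales} we find a range of cylindrical scales that is long compared to all the scales below it. In Sections \ref{sec_alg} and \ref{sec_oval} we use degree theory to find an algebraic model, respectively an ancient oval, with the right moments. The results of Bamler-Lai enter only in Section \ref{sec_oval}.

\section{Axis estimate}\label{sec_axis}

We work with the function $u=-T$, up to an additive constant. At regular points we have $Du=\nu/H$, where $\nu$ is the outward unit normal, and
\begin{equation}\label{eq_u}
\Delta u-\frac{D^2u(Du,Du)}{|Du|^2}=1.
\end{equation}
Let $\Lambda\geq 1$. We call a $C^1$-function $u$ on a convex open set $\Omega$ a \emph{$\Lambda$-solution} if $Du$ is $\Lambda$-Lipschitz, if $u$ is smooth and satisfies \eqref{eq_u} wherever $Du\neq 0$, and if for every closed ball $\bar B_h(Y)\subset\Omega$ we have
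\begin{equation}\label{sphere_comp}
u(Z)\leq\max_{\bar B_h(Y)}u-\frac{h^2-|Z-Y|^2}{2n}\qquad\textrm{for }Z\in \bar B_h(Y).
\end{equation}

\begin{lemma}[regularity]\label{lem_reg}
For an $\alpha$-noncollapsed flow, $u$ is a $\Lambda(n,\alpha,A)$-solution on every convex open subset of $K_0$ on which $|Du|\leq A\sqrt T$. Moreover, there are $\Lambda$ and $c_0\in(0,1)$, depending only on $n$ and $\alpha$, such that $u$ is a $\Lambda$-solution on $B_{c_0}(X)$, with $T\geq 1/2$ there, whenever $T(X)=1$ and $|Du(X)|\leq c_0$.
\end{lemma}

\begin{proof}
Inequality \eqref{sphere_comp} is the comparison with shrinking spheres. By \cite{CM3}, the function $u$ is twice differentiable in the interior of $K_0$ and smooth away from its critical points, where the Hessian equals $D^2\cy$ up to rotation. At regular points we have
\begin{equation}
|D^2u|\leq C\big(H^{-1}|A|+H^{-2}|\nabla H|+H^{-3}|\partial_tH|\big).
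\end{equation}
The right hand side is bounded by the curvature estimate from \cite[Theorem 1.8 and Section 4]{HK1}, applied at the scale $\min(H^{-1},\sqrt T)$. This proves the first assertion. For the second one, consider the largest ball around $X$ on which $T>1/2$ and $|Du|<1$. The Hessian bound gives a lower bound for its radius.
\end{proof}

The following proposition is our substitute for the linearized equation near the axis.

\begin{proposition}[approximate maximum principle]\label{prop_max}
There is a constant $K=K(n,\Lambda)$ with the following property. Let $u$ and $v$ be $\Lambda$-solutions on $\Omega$, let $\varphi\in C^2(\Omega)$, and suppose that
\begin{equation}
|Du|,|Dv|\leq\theta\qquad\textrm{and}\qquad |D\varphi|,|D^2\varphi|\leq\eps,\qquad\textrm{where }0<\eps\leq\theta\leq 1.
\end{equation}
If $U$ is a bounded open set whose $2K\eps$-neighborhood is contained in $\Omega$, then
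\begin{equation}
\max_{\bar U}\,(v-u-\varphi)\leq\max_{\partial U}\,(v-u-\varphi)+7K\theta\eps.
\end{equation}
\end{proposition}

\begin{proof}
Set $h=K\eps$ and $\psi=v-\varphi$. Let $(X,Y)$ be a maximum point of
\begin{equation}
\Phi(X,Y)=\psi(X)-u(Y)\qquad\textrm{on }\{X\in\bar U,\ |X-Y|\leq h\}.
\end{equation}
We have $\max_{\bar U}(\psi-u)\leq\Phi(X,Y)\leq(\psi-u)(X)+\theta h$. As $\psi-u$ is $3\theta$-Lipschitz, the assertion follows if $\dist(X,\partial U)\leq 2h$. We assume that $\dist(X,\partial U)>2h$, and derive a contradiction for large $K$.

We first bound the gradient at $X$ from below. Since $X$ maximizes $\psi$ on $\bar B_h(Y)\subset U$, we have $v\leq v(X)+2h\eps$ on this ball. Set $a=|X-Y|$. Applying \eqref{sphere_comp} to $v$ at $Z=X$ gives $h^2-a^2\leq 4nh\eps$, so $a\geq h/2$ if $K$ is large. Next, let $Z$ be the point on the segment from $X$ to $Y$ at distance $b=h/(8n\Lambda)$ from $X$. Then $h^2-|Z-Y|^2\geq b(2a-b)\geq bh/2$, and hence
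\begin{equation}
v(X)-b|Dv(X)|-\frac{\Lambda b^2}{2}\leq v(Z)\leq v(X)+2h\eps-\frac{bh}{4n}.
\end{equation}
For $K\geq 256n^2\Lambda$ this yields $|Dv(X)|\geq h/(8n)$. Thus $p:=D\psi(X)$ satisfies
\begin{equation}
\tau:=\frac{h}{|p|}\leq 10n.
\end{equation}
In particular $p\neq0$, so $X=Y+h\nu$ with $\nu=p/|p|$. Translating both points simultaneously we see that $Du(Y)=p$. Hence $v$ is smooth near $X$, and $u$ is smooth near $Y$.

Now set $\kappa=1/(n|p|)$. For a unit vector $e\perp\nu$ we consider the admissible variation
\begin{equation}
Y(s)=Y+se,\qquad X(s)=Y(s)+h\big(\cos(\kappa s)\nu+\sin(\kappa s)e\big).
\end{equation}
The second derivative test gives
\begin{equation}
(1+h\kappa)^2D^2\psi(X)(e,e)-h\kappa^2|p|\leq D^2u(Y)(e,e).
\end{equation}
We sum this over an orthonormal basis of $\nu^\perp$. Using \eqref{eq_u} for $u$, and $h\kappa=nh\kappa^2|p|=\tau/n$, we get
\begin{equation}\label{gain}
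\tr_{\nu^\perp}D^2\psi(X)\leq\frac{1}{1+\tau/n}\leq 1-\frac{\tau}{11n}.
\end{equation}
On the other hand, the unit vector $Dv/|Dv|$ at $X$ differs from $\nu$ by at most $2\eps/|p|$. Using \eqref{eq_u} for $v$, and $|p|\leq 1$, we obtain
\begin{equation}
\tr_{\nu^\perp}D^2\psi(X)\geq 1-(4\Lambda+n)\frac{\eps}{|p|}=1-\frac{4\Lambda+n}{K}\tau.
\end{equation}
For $K>11n(4\Lambda+n)$ this contradicts \eqref{gain}.
\end{proof}

\begin{theorem}[axis estimate]\label{thm_axis}
Let $0<a\leq 1$ and $0<\theta\leq 1/3$. Suppose that $u$ and $v$ are $\Lambda$-solutions on $\{|x-x_0|<2a,\ |z|<2\theta\}$, with $|Du|,|Dv|\leq 3\theta$ and $|v-u|\leq\mu$. If $\mu\leq\mu_0(n,\Lambda,a,\theta)$, then for $|z|\leq\theta$ we have
\begin{equation}
\min_\Gamma\,(v-u)-C\frac{\theta}{a^2}\mu\leq (v-u)(x_0,z)\leq\max_\Gamma\,(v-u)+C\frac{\theta}{a^2}\mu,
\end{equation}
where $\Gamma=\{|x-x_0|\leq a,\ |z|=\theta\}$ and $C=C(n,\Lambda)$.
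\end{theorem}

\begin{proof}
We apply Proposition \ref{prop_max} (approximate maximum principle), with $3\theta$ in place of $\theta$, to
\begin{equation}
U=\{|x-x_0|<a,\ |z|<\theta\},\qquad\varphi=2\mu a^{-2}|x-x_0|^2,\qquad\eps=8\mu a^{-2}.
\end{equation}
For $|x-x_0|=a$ we have $v-u-\varphi\leq-\mu\leq\max_\Gamma(v-u)$. This gives the upper bound. The lower bound follows by exchanging $u$ and $v$.
\end{proof}

\section{Difference estimate}\label{sec_diff}

In polar coordinates $z=r\omega$, the linearization of \eqref{eq_u} at $\cy$ is
\begin{equation}
Lw=\Delta_xw+\frac{m}{r}\partial_rw+\frac{1}{r^2}\Delta_{S^m}w.
\end{equation}
If $Y$ is a spherical harmonic of degree $l$, then the function
\begin{equation}\label{separated}
r^{\beta_l}Y(\omega)f(x,-r^2/2m),\qquad\textrm{where }\beta_l=l(l+m-1)/m,
\end{equation}
solves $Lw=0$ if and only if $f(x,t)$ solves the heat equation. If $f$ is a parabolically homogeneous caloric polynomial of degree $i$, then \eqref{separated} is continuous on $\R^{n+1}$ and homogeneous of degree $i+\beta_l$.

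We call $\delta>0$ \emph{admissible} if, for every $m\leq n$, none of the numbers $i+\beta_l$ equals $2+\delta$. For admissible $\delta$ we denote by $\J$ the finite dimensional span of the above homogeneous solutions of degree less than $2+\delta$. All irrational $\delta$ are admissible. The number $\delta=1/n$ is admissible too, and since $\beta_2=2+2/m$, in this case $\J$ consists of the polynomials
\begin{equation}\label{quadratic}
a+\langle b,x\rangle+\tfrac12\langle Sx,x\rangle-(\tr S)\,\cy+\tfrac1m\langle z,\xi+Bx\rangle.
\end{equation}

\begin{lemma}[Jacobi fields]\label{lem_jacobi}
If $Lw=0$ and $|w|\leq C(1+|X|)^{2+\delta}$ on $\{z\neq0\}$, then $w\in\J$.
\end{lemma}

\begin{proof}
The component of $w$ along a spherical harmonic has the form \eqref{separated}, where $f$ is caloric for $t<0$. On $\{t\leq t_0\}$, for any $t_0<0$, the function $f$ has polynomial growth. Hence it is a polynomial. In the region $\{|x|\leq r,\ r\geq 1\}$ we have $|f|\leq Cr^{2+\delta-\beta_l}$, so its parabolic degree is at most $2+\delta-\beta_l$. In particular, $f=0$ if $\beta_l>2+\delta$.
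\end{proof}

\begin{proposition}[compactness of differences]\label{prop_compact}
Let $u_i$ and $v_i$ be $\Lambda$-solutions on balls that exhaust $\R^{n+1}$, and suppose that both sequences converge locally uniformly to $\cy$. Let $\mu_i\to0$ be such that $w_i=(v_i-u_i)/\mu_i$ satisfies $|w_i|\leq(1+|X|)^{2+\delta}$. Then a subsequence of $w_i$ converges to an element of $\J$, locally uniformly on all of $\R^{n+1}$.
\end{proposition}

\begin{proof}
By the Hessian bound, $u_i$ and $v_i$ converge in $C^1_{\mathrm{loc}}$. Away from the axis, their level sets are therefore radial graphs over any given compact subset of $\R^k\times S^m\times(-\infty,0)$. These graphs move by mean curvature and have bounded $C^{1,1}$-norm, so by Schauder theory they converge smoothly. The difference of the two graph functions solves a linear uniformly parabolic equation with uniformly smooth coefficients. By the mean value theorem it agrees with $u_i-v_i$ up to a uniformly smooth factor that is bounded away from zero. Interior estimates now show that a subsequence of $w_i$ converges in $C^\infty_{\mathrm{loc}}(\{z\neq 0\})$ to a solution $P$ of $LP=0$. By Lemma \ref{lem_jacobi} (Jacobi fields) we have $P\in\J$.

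Fix $R<\infty$ and a small number $a>0$, and set $\theta=a^3$. For large $i$, Theorem \ref{thm_axis} (axis estimate) applies at all $x_0$ with $|x_0|\leq R$, with $\mu=(R+4)^{2+\delta}\mu_i$. It yields
\begin{equation}
\limsup_{i\to\infty}\sup_{|x|\leq R,\,|z|\leq\theta}|w_i-P|\leq \sup_{|x_0|\leq R}\ \operatorname*{osc}_{|x-x_0|\leq a,\,|z|\leq\theta}P+C(R+4)^{2+\delta}a.
\end{equation}
Since $P$ is continuous, the right hand side tends to zero as $a\to 0$. This proves the proposition.
\end{proof}

For a function $w$ we write $w_s(X)=s^{-2}w(sX)$. For a $k$-dimensional linear subspace $E$ we set $\cy_E=\dist(\cdot,E)^2/2m$. We say that $u$ has an \emph{$\eta$-neck at scale $s$ with axis $E$} if
\begin{equation}
\sup_{B_1}\big|(u-u(0))_s-\cy_E\big|\leq\eta.
\end{equation}
This includes the spherical case $k=0$. Necks at other centers are defined by translation. We always take $\eta$ so small that $k$ is constant along any interval of neck scales. Given two functions $u$ and $v$, we set
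\begin{equation}
d(s)=s^{-2}\sup_{B_s}|v-u|.
\end{equation}
Finally, a \emph{moment map} is a bounded linear map $J$ from $C^0(\bar B_1)$ to a finite dimensional normed space, whose restriction to $\J$ is injective.

\begin{theorem}[difference estimate]\label{thm_diff}
Given $\Lambda$, an admissible $\delta$ and a moment map $J$, there are $\eta_0>0$ and $C_0<\infty$ with the following property. Let $u$ and $v$ be $\Lambda$-solutions on $B_1$, and let $0<r\leq 1$. Suppose that for all $s\in[r,1]$ the function $u$ has an $\eta_0$-neck at scale $s$ and $d(s)\leq\eta_0$, and that $\R^k\times\{0\}$ is an axis at scale $r$. Then
\begin{equation}
d(s)\leq C_0s^\delta\Big(d(1)+r^{-\delta}\big|J(v-u)_r\big|\Big)\qquad\textrm{for all }s\in[r,1].
\end{equation}
\end{theorem}

\begin{proof}
Otherwise there are $u_i,v_i,r_i$ that satisfy the hypotheses with $\eta_0=1/i$, and for which
\begin{equation}\label{contra}
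A_i:=\max_{s\in[r_i,1]}s^{-\delta}d_i(s)>i\Big(d_i(1)+r_i^{-\delta}\big|J(v_i-u_i)_{r_i}\big|\Big).
\end{equation}
We can assume that $u_i(0)=0$. Let $s_i$ be a maximum point. Since $d_i(s)\leq s^{-2}d_i(1)$, we have $s_i\to0$. After passing to a subsequence, the functions $(u_i)_{s_i}$ and $(v_i)_{s_i}$ converge locally uniformly on $\R^{n+1}$ to the same function $\cy_E$, and $r_i/s_i$ converges to some $r'\in[0,1]$. The functions $w_i=(v_i-u_i)_{s_i}/d_i(s_i)$ satisfy
\begin{equation}
\sup_{B_1}|w_i|=1\qquad\textrm{and}\qquad\sup_{B_R}|w_i|\leq R^{2+\delta}\quad\textrm{for }r_i/s_i\leq R\leq 1/s_i.
\end{equation}
By Proposition \ref{prop_compact} (compactness of differences), a subsequence converges locally uniformly to a function $P$ with $\sup_{B_1}|P|=1$, which belongs to $\J$ in coordinates adapted to $E$.

If $r'=0$, then $P=O(|X|^{2+\delta})$ as $X\to0$. Since $P$ is a finite sum of homogeneous functions of lower degree, this forces $P=0$. If $r'>0$, then $E=\R^k\times\{0\}$, and \eqref{contra} gives
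\begin{equation}
|JP_{r'}|=\lim_{i\to\infty}\frac{|J(v_i-u_i)_{r_i}|}{A_is_i^\delta}=0.
\end{equation}
As $P_{r'}\in\J$, we again get $P=0$. This contradiction proves the theorem.
\end{proof}

\section{Neck scales}\label{sec_scales}

In this section, we consider an $\alpha$-noncollapsed flow of compact domains with entropy at most $\Lambda_0$. By Huisken's monotonicity formula \cite{Hu}, the density ratio
\begin{equation}
\Theta(X,s)=\int_{\partial K_{T(X)-s^2}}(4\pi s^2)^{-n/2}e^{-|Y-X|^2/4s^2}\,d\mathcal H^n(Y)
\end{equation}
is nondecreasing in $s$ and bounded by $\Lambda_0$. We denote by $\lambda_0,\ldots,\lambda_{n-1}$ the densities of the shrinking cylinders $\R^k\times S^{n-k}$, which are distinct. The next lemma is a standard ingredient of quantitative stratification, see \cite{CHN}.

\begin{lemma}[pinched densities]\label{lem_pinch}
For every $\eta>0$ there are $\sigma>0$ and $A>1$, depending also on $n,\alpha,\Lambda_0$, with the following property. If
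\begin{equation}
A|Du(X)|\leq s\leq A^{-1}\sqrt{T(X)}\qquad\textrm{and}\qquad\Theta(X,As)-\Theta(X,s/A)\leq\sigma,
\end{equation}
then $u$ has an $\eta$-neck centered at $X$ at scale $s$, and $|\Theta(X,s)-\lambda_k|\leq\eta$ for some $k$.
\end{lemma}

\begin{proof}
Consider a sequence with $\sigma\to0$ and $A\to\infty$, normalized such that $X=0$, $s=1$ and $u(0)=0$. By Lemma \ref{lem_reg} (regularity), a subsequence converges in $C^1_{\mathrm{loc}}$ to a $\Lambda$-solution $u$ on $\R^{n+1}$, and the convergence is smooth where $Du\neq 0$. By the monotonicity formula we have $\langle Y,Du(Y)\rangle=2u(Y)$ on $\{u>0,\ Du\neq0\}$. The critical set has empty interior by \eqref{sphere_comp}, so this identity holds on all of $\{u>0\}$. Hence $u$ is homogeneous of degree two on this set, and has no critical points there.

It follows that $\{u=1\}$, which is nonempty by \eqref{sphere_comp}, is a smooth properly embedded shrinker with $H>0$ and finite entropy. By \cite[Theorem 0.17]{CM1} each of its components is a round sphere or cylinder. Any two of these intersect, so there is only one component, and $u=\cy_E$ for some $E$. The smooth convergence and the entropy bound imply that $\Theta(0,1)$ converges to $\lambda_{\dim E}$.
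\end{proof}

\begin{proposition}[long neck]\label{prop_long}
For all $\eta,\delta>0$ there are $c>0$ and $C<\infty$, depending also on $n,\alpha,\Lambda_0$, with the following property. Suppose that $T(X)=1$, and that $\rho\in(0,c]$ satisfies $\rho\geq|Du(X)|$. Then there are scales $\rho\leq r<R\leq c_0$ such that $u$ has an $\eta$-neck centered at $X$ at every scale in $[r,R]$, and
\begin{equation}\label{long}
\Big(\frac r\rho\Big)^2\Big(\frac rR\Big)^\delta\leq C\rho^{a(\delta)},\qquad\textrm{where }\ a(\delta)=\frac{2}{(1+2/\delta)^n-1}.
\end{equation}
\end{proposition}

\begin{proof}
We measure sets of scales with respect to $ds/s$. Let $\sigma$ and $A$ be the constants from Lemma \ref{lem_pinch} (pinched densities), where we can assume that $\sigma$ is smaller than the gaps between the numbers $\lambda_k$. By monotonicity, the sets
\begin{equation}
I_k=\{s\in[\rho,c_0] : |\Theta(X,s)-\lambda_k|\leq\sigma/2\}
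\end{equation}
are disjoint intervals. Let $\sigma'$ and $A'$ be the constants that the same lemma provides for $\sigma/2$ in place of $\eta$. Every $s\in[A'\rho,c_0/A']$ outside of these intervals satisfies $\Theta(X,A's)-\Theta(X,s/A')>\sigma'$. The integral of this difference is at most $2\Lambda_0\log A'$. Hence the intervals $I_k$ cover $[\rho,c_0]$ up to a set of bounded measure. We now remove a piece of length $\log(2A)$ from both ends of each $I_k$. This leaves at most $n$ closed intervals of $\eta$-neck scales, which cover $[\rho,c_0]$ up to a set of measure at most $C_1=C_1(n,\alpha,\Lambda_0,\eta)$. If $c$ is small, then at least one of them has positive length.

We list the intervals of positive length starting from the smallest scales, denote their lengths by $\ell_1,\ell_2,\ldots$, and set $S_i=\ell_1+\ldots+\ell_i$ and $S_0=0$. Let $b$ be the maximum of $\delta\ell_i-2S_{i-1}$, and let $[r,R]$ be an interval for which it is attained. Then $S_i\leq(1+2/\delta)S_{i-1}+b/\delta$ for all $i$. By induction, the total length is at most $b/a(\delta)$, and therefore
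\begin{equation}
b\geq a(\delta)\big(\log(c_0/\rho)-C_1\big).
\end{equation}
For the chosen index $i$ we have $\log(r/\rho)\leq S_{i-1}+C_1$. So the left hand side of \eqref{long} is at most $e^{2C_1-b}$, which implies the assertion.
\end{proof}

\section{Approximation by algebraic models}\label{sec_alg}

In this section, we fix an admissible $\delta$ and set $N=\lfloor2+\delta\rfloor$. The symbol $o(1)$ refers to the limit $\gamma\to0$, and is uniform in the polynomial $q$.

\begin{lemma}[noncollapsing of models]\label{lem_model}
For small $\gamma$, the set $K^q$ from \eqref{model} is a compact smooth domain, which satisfies $H\geq1/4$ and is $1/4$-noncollapsed.
\end{lemma}

\begin{proof}
Let $G=\cy+q+\gamma^2|x|^{2N+2}$ and $\ell=\gamma^{-1/(N+1)}$. For bounded $z$ we have $|q|\leq C\ell^{-1}(1+|x|/\ell)^N$, while the last term of $G$ equals $(|x|/\ell)^{2N+2}$. Hence $|x|\leq2\ell$ and $\cy\leq1+o(1)$ on $K^q$. In the region $\{|x|\leq3\ell,\ |z|\leq 2\sqrt m+3\}$ the first and second derivatives of $G-\cy$ are $o(1)$, and so is $\langle X,Dq\rangle$. In particular, $|D^2G|\leq2$ there. On $\partial K^q$ we obtain
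\begin{equation}
\langle X,DG\rangle=2\cy+(2N+2)\gamma^2|x|^{2N+2}+o(1)\geq1,
\end{equation}
so the boundary is smooth. Moreover, on $\partial K^q$ we have $|DG|\leq2$ and
\begin{equation}
H|DG|=\tr_{\nu^\perp}D^2G\geq1-o(1)\geq\tfrac12.
\end{equation}
By Taylor's formula there are interior and exterior tangent balls of radius $|DG|/2\geq1/(4H)$.
\end{proof}

We decompose $\J=\J'\oplus\J''$. Here $\J''$ consists of the functions $\frac1m\langle z,\xi+Bx\rangle$, and $\J'$ is spanned by the remaining homogeneous solutions \eqref{separated}. Given $P\in\J'$, we expand its restriction to $\{\cy=1\}$ in spherical harmonics, and extend these as harmonic polynomials in $z$. Since $l\leq\beta_l$, this yields a polynomial $q_P$ of degree at most $N$, which depends linearly on $P$ and agrees with $P$ on $\{\cy=1\}$. We fix a norm on $\J$ that dominates the coefficients of $q_{P'}$, where $P'$ is the component of $P$ in $\J'$. For $P=P'+\frac1m\langle z,\xi+Bx\rangle$ with $|P|\leq\gamma$ we set
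\begin{equation}
v^P(X)=1-T^{q_{P'}}\big(e^{\hat B}X+(0,\xi)\big),\qquad\textrm{where }\hat B(x,z)=(-B^tz,Bx),
\end{equation}
and where $T^q$ is the arrival time of $K^q$. Thus $-v^P$ is the arrival time of an $(N,\gamma)$-model. If $\delta=1/n$, then this model is symmetric by \eqref{quadratic}. The function $v^P$ depends continuously on $P$ in the supremum norm. Indeed, the flows move strictly inwards, so for nearby parameters each initial domain contains the time $\eps$ slice of the other flow, and we can apply the comparison principle.

\begin{proposition}[linearization of models]\label{prop_lin}
For small $\gamma$ and $|P|\leq\gamma$, the function $v^P$ is a $\Lambda(n)$-solution on $B_1$, and
\begin{equation}
\sup_{B_1}|v^P-\cy|\leq C_1\gamma,\qquad\qquad\|v^P-\cy-P\|_{L^1(B_1)}=o(\gamma).
\end{equation}
\end{proposition}

\begin{proof}
On $B_1$ we have $\cy(e^{\hat B}X+(0,\xi))=\cy+\frac1m\langle z,\xi+Bx\rangle+O(\gamma^2)$. It therefore suffices to treat $P\in\J'$, and to prove the estimates on the larger ball $B_{9/8}$.

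Set $R_\gamma=\gamma^{-1/4N}$. The translates of $\partial K^{q_P}$ by vectors $(x_0,0)$ with $|x_0|\leq 2R_\gamma$ converge locally smoothly to $\{\cy=1\}$ as $\gamma\to 0$. By pseudolocality and uniqueness \cite{INS,CY}, their flows converge locally smoothly for $t\in[0,1)$ to the cylinder with radius $\varrho(t)=\sqrt{2m(1-t)}$. Moreover, the bound $H\geq1/4$ is preserved, so $|Dv^P|\leq4$. Hence $v^P-\cy=o(1)$ on $\{|x|<2R_\gamma,\ |z|<6/5\}$, and the arrival time is at least $1/4$ there. By Lemma \ref{lem_model} (noncollapsing of models) and Lemma \ref{lem_reg} (regularity), $v^P$ is a $\Lambda(n)$-solution on this set. By interpolation, $Dv^P-D\cy=o(1)$ for $|x|\leq R_\gamma$ and $|z|\leq9/8$.

Next, fix $t_1<1$. For $|x|\leq R_\gamma$ and $0\leq t\leq t_1$ the flow is a radial graph $|z|=V(x,\omega,t)$, where $V-\varrho=o(1)$ in $C^2$ and
\begin{equation}
V_t=\Delta_xV+\frac{\Delta_{S^m}V}{V^2}-\frac mV+O(|\nabla V|^2).
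\end{equation}
Since $LP=0$, the function $\phi=-m\varrho^{-1}P(x,\varrho\omega)$ solves the linearization of this equation at $\varrho$. Writing $\langle x\rangle=(1+|x|^2)^{1/2}$, we infer that $f=V-\varrho-\phi$ satisfies
\begin{equation}
\big|f_t-\Delta_xf-V^{-2}\Delta_{S^m}f\big|\leq C(|f|+|\nabla f|)+C\gamma^2\langle x\rangle^{2N}.
\end{equation}
At $t=0$ we have $|f|\leq C\gamma^2\langle x\rangle^{2N+2}$ by the definition of $q_P$, and for $|x|=R_\gamma$ we have $|f|\leq1\leq\gamma^2\langle x\rangle^{8N}$. For large $A$, the function $A\gamma^2e^{At}\langle x\rangle^{8N}$ is thus a barrier for $\pm f$. At a point $X=(x,V\omega)$ of the time $t$ slice we have $v^P=\varrho^2/2m$ and $\cy=V^2/2m$. Hence, for every $\theta>0$ and $\gamma$ small depending on $\theta$, we get
\begin{equation}\label{off_axis}
|v^P-\cy-P|\leq C_\theta\gamma^2\langle x\rangle^{8N}\qquad\textrm{for }|x|\leq R_\gamma\textrm{ and }\theta\leq|z|\leq9/8.
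\end{equation}

Finally, let $D(R)$ be the supremum of $|v^P-\cy|$ over $\{|x|\leq R,\ |z|\leq9/8\}$. We apply Theorem \ref{thm_axis} (axis estimate) to $v^P$ and $\cy$, with $a=1$ and with $\theta$ fixed such that $C\theta\leq1/2$. Together with \eqref{off_axis} this gives
\begin{equation}
D(R)\leq C\gamma(1+R)^{8N}+\tfrac12D(R+2)\qquad\textrm{for }R+2\leq R_\gamma.
\end{equation}
Iterating this inequality and using $D(R_\gamma)\leq1$, we conclude that $D(2)\leq C\gamma+C2^{-R_\gamma/2}\leq C\gamma$. This is the first estimate. The second one follows from the first one and \eqref{off_axis}.
\end{proof}

For the rest of the paper we fix a radial function $\zeta\in C^\infty(\R^{n+1})$ with integral one, which is positive on $B_1$ and vanishes elsewhere. We set
\begin{equation}
p(w)=\int\zeta\,Dw,\qquad M(w)=\int\zeta\,D^2w.
\end{equation}
By integration by parts these are bounded linear maps on $C^0(\bar B_1)$. If $u$ has an $\eta$-neck at scale $s$, then the span $E(s)$ of the eigenvectors for the $k$ smallest eigenvalues of $M(u_s)$ is the axis of a $C\eta$-neck. It depends continuously on $s$.

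\begin{proposition}[matching a model]\label{prop_match}
Given $\Lambda$, for every sufficiently small $\gamma>0$ there is a constant $C<\infty$ with the following property. If $u$ is a $\Lambda$-solution on $B_1$ with $\gamma^2$-necks at all scales in $[r,1]$, then there is an $(N,\gamma)$-model with arrival time $-v$, such that
\begin{equation}
\sup_{B_s}|v-u|\leq Cs^{2+\delta}\qquad\textrm{for all }s\in[r,1].
\end{equation}
More precisely, if $u(0)=0$ and $\R^k\times\{0\}$ is an axis at scale $1$, then $v=v^P$ for some $|P|\leq\gamma$.
\end{proposition}

\begin{proof}
We normalize as in the last sentence, and we can assume that $\Lambda\geq\Lambda(n)$. Let $J$ be the $L^2(B_1)$-orthogonal projection to $\J$, and let $\eta_0$ and $C_0$ be the constants from Theorem \ref{thm_diff} (difference estimate). We write $d_P$ for the function $d$ of the pair $u,v^P$. By Proposition \ref{prop_lin} (linearization of models) we have $d_P(1)\leq2C_1\gamma$.

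Let $2+\delta'<2+\delta$ be the largest degree that occurs in $\J$. Then the mean value of $|P_s|$ over $B_1$ is at least $c_1s^{\delta'}|P|$ for all $s\leq1$ and $P\in\J$, where $c_1>0$. We fix $s_1\in(0,1)$, independently of $\gamma$, such that
\begin{equation}\label{s1}
8C_0C_1s_1^\delta\leq c_1s_1^{\delta'}.
\end{equation}
If $r\geq s_1$ we can take $P=0$, so assume that $r<s_1$. We choose a continuous path of rotations $O(s)$, for $s\in[r,s_1]$, that map $\R^k\times\{0\}$ to $E(s)$ and satisfy $O(s_1)=\mathrm{id}+o(1)$. Consider the map
\begin{equation}
F(P,s)=J\big((v^P-u)_s\circ O(s)\big)\in\J
\end{equation}
on the closure of the relatively open set
\begin{equation}
\mathcal O=\Big\{(P,s)\in\J\times[r,s_1] \,:\, |P|<\gamma,\ \max_{[s,1]}d_P<\eta_0\Big\}.
\end{equation}

We claim that all zeros of $F$ lie in $\mathcal O$. Indeed, at a zero $(P,s)$ the difference estimate gives
\begin{equation}\label{apriori}
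d_P(s')\leq2C_0C_1\gamma\,s'^{\,\delta}\qquad\textrm{for all }s'\in[s,1],
\end{equation}
which is less than $\eta_0$ for small $\gamma$. On the other hand, by Proposition \ref{prop_lin} we have $d_P(s_1)\geq c_1s_1^{\delta'}|P|-o(\gamma)$. In view of \eqref{s1} this yields $|P|\leq\gamma/4+o(\gamma)<\gamma$, which proves the claim.

By homotopy invariance, the degree of $F(\cdot,s)$ over $0$ on the slice of $\mathcal O$ at $s$ does not depend on $s$. For small $\gamma$ the slice at $s_1$ is the whole ball $\{|P|<\gamma\}$, and $F(P,s_1)=P_{s_1}+o(\gamma)$ by Proposition \ref{prop_lin}. Since $P\mapsto P_{s_1}$ is a linear isomorphism of $\J$, the degree is not zero. Hence $F(\cdot,r)$ has a zero, and \eqref{apriori} is the asserted estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_alg} (approximation by algebraic models)]
Since $a(\delta)\to\infty$ as $\delta\to\infty$, there is an admissible $\delta$ with $a(\delta)\geq j$. For $j=\delta_n$ we take $\delta=1/n$, so that $N=2$ and the models are symmetric. By scaling we can assume that $t=1$. Let $\Lambda$ be the constant from Lemma \ref{lem_reg} (regularity), and fix $\gamma$ such that Proposition \ref{prop_match} (matching a model) holds for all $k$. Let $[r,R]$ be the interval from Proposition \ref{prop_long} (long neck) for $\eta=\gamma^2$. Applying Proposition \ref{prop_match} on $B_R(X)$ we obtain a model with
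\begin{equation}\label{final}
\rho^{-2}\sup_{B_\rho(X)}|T-T'|\leq\rho^{-2}\sup_{B_r(X)}|T-T'|\leq C\Big(\frac r\rho\Big)^2\Big(\frac rR\Big)^\delta\leq C\rho^{j}.
\end{equation}
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sing} (osculation at singular points)]
Choose an admissible $\delta\geq j$, and fix $\gamma$ as above. Since $Du(X)=0$ and $\Theta(X,s)$ converges as $s\to0$, Lemma \ref{lem_pinch} (pinched densities) provides $\gamma^2$-necks at all scales in some interval $(0,R]$. We apply Proposition \ref{prop_match} (matching a model) on $B_R(X)$ with $r\to0$. The parameters $P$ converge along a subsequence, and the limit gives the desired model.
\end{proof}

\section{Approximation by ancient ovals}\label{sec_oval}

In this section, we take $\delta=1/n$ and work with the map
\begin{equation}
Jw=\Big(\int\zeta w,\ p(w),\ M(w)|_{\R^k\times\{0\}}\Big),
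\end{equation}
where $M(w)$ is viewed as a linear map of $\R^{n+1}$. By \eqref{quadratic} this is a moment map.

For $1\leq k\leq n-1$, let $\mathcal A_k$ be the class of ancient noncollapsed flows whose tangent flow at $-\infty$ is the cylinder with axis $\R^k\times\{0\}$. These flows sweep out $\R^{n+1}$, have entropy $\lambda_k$, and are $1$-noncollapsed by \cite{HK2}. So their negative arrival times are $\Lambda(n)$-solutions on $\R^{n+1}$. These functions are convex by Hamilton's Harnack inequality \cite{Ha,BoL}. We use the following results of Bamler-Lai.

\begin{theorem}[{the invariant $Q$, see \cite[Section 1.3]{BL1} and \cite[Section 1.2]{BL2}}]\label{thm_BL}
To each flow in $\mathcal A_k$ one can assign a nonnegative symmetric $k\times k$ matrix $Q$ with the following properties.
\begin{enumerate}
\item The matrix $Q$ is invariant under space-time translations, is continuous on $\mathcal A_k$, and vanishes for the cylinder. Any limit of flows in $\mathcal A_k$ with bounded $Q$ lies in $\mathcal A_k$, unless it is a static plane or empty.
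\item For each $Q\geq0$ there is a flow $\mathcal M^Q\in\mathcal A_k$ with invariant $Q$, which depends continuously on $Q$ and becomes extinct at time zero. It is invariant under rotations of $z$ and under $x\mapsto-x$. It splits off $\ker Q$, and it is compact if $Q>0$.
\item Every flow in $\mathcal A_k$ is either a translate of $\mathcal M^Q$, or a translator with velocity in $\ker Q$.
\end{enumerate}
\end{theorem}

\begin{proposition}[ovals with prescribed moments]\label{prop_exist}
For every $\eta>0$ there is an $\eps>0$ with the following property. Given $b\in\R^k$ and a positive definite $k\times k$ matrix $S$ with $|b|,|S|\leq\eps$, there is an ancient oval with arrival time $-v$, such that $v$ has $\eta$-necks at all scales $s\geq1$, with axis $\R^k\times\{0\}$ at scale $1$, and
\begin{equation}
p(v)=(b,0),\qquad M(v)(e,0)=(Se,0)\quad\textrm{for all }e\in\R^k.
\end{equation}
\end{proposition}

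\begin{proof}
Let $-v^Q$ be the arrival time of $\mathcal M^Q$, and set $v^{Q,y}=v^Q(\cdot+(y,0))-v^Q(y,0)$ for $y\in\R^k$. By rotational symmetry, $p(v^{Q,y})=(b(Q,y),0)$, and $M(v^{Q,y})$ is block diagonal. Its first block $S(Q,y)\geq0$ is the derivative of $b(Q,y)$ with respect to $y$. If $Q_i\to Q$ and $b(Q_i,y_i)$ is bounded, then a subsequence of $v^{Q_i,y_i}$ converges in $C^1_{\mathrm{loc}}$ to a convex $\Lambda$-solution $v$ on $\R^{n+1}$. The corresponding limit flow is neither static nor empty, so it lies in $\mathcal A_k$ and has invariant $Q$. We will repeatedly take such limits.

We also need the following observation. If $\langle M(v)e,e\rangle=0$ for a flow in $\mathcal A_k$, then by convexity $\partial_ev=\langle\nu,e\rangle/H$ is constant on $B_1$. The regular time slices are connected and real analytic, so this function is constant on each of them that meets $B_1$.

\emph{Step 1: If $Q>0$, then $y\mapsto b(Q,y)$ is a diffeomorphism of $\R^k$.} On a compact time slice $\langle\nu,e\rangle$ changes sign, so $S(Q,y)>0$ by the observation. Thus our map is the gradient of a strictly convex function, and it remains to check that it is proper. Suppose that $|y_i|\to\infty$ while $b(Q,y_i)$ stays bounded. The convex sets $\{v^{Q,y_i}\leq0\}$ contain the points $0$ and $(-y_i,0)$. We therefore obtain a noncompact limit flow with invariant $Q>0$, which contradicts Theorem \ref{thm_BL} (the invariant $Q$).

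\emph{Step 2: If $Q_i$ converges to a singular matrix and $b(Q_i,y_i)$ is bounded, then $\det S(Q_i,y_i)\to0$.} Indeed, by Theorem \ref{thm_BL} any limit flow either splits off a line or translates, in some direction $e\in\R^k\times\{0\}$. In both cases $\partial_ev$ is constant.

\emph{Step 3: If $|Q_i|\leq1$, $b(Q_i,y_i)\to0$ and $S(Q_i,y_i)\to0$, then $Q_i\to0$ and $v^{Q_i,y_i}\to\cy$. Moreover, for large $i$ there are $\eta$-necks at all scales $s\geq1$.} For any limit $v$, the observation shows that some regular time slice is invariant under translations in $\R^k$. By convexity the same holds at all earlier times. By rotational symmetry the limit is the round shrinking cylinder, so $v=\cy$ and $Q_i\to0$. This gives the necks on any bounded range of scales. It also gives $\Theta_i(0,1)\to\lambda_k$. Since $\Theta_i(0,s)\leq\lambda_k$ for all $s$, Lemma \ref{lem_pinch} (pinched densities) gives the necks at the remaining scales.

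To conclude, let $\mathcal Q=\{Q>0 : |Q|<1\}$, which is an open set of symmetric matrices. By Step 1, for $Q>0$ and $b'\in\R^k$ there is a unique $y$ with $b(Q,y)=b'$, and $\Sigma_{b'}(Q):=S(Q,y)$ depends continuously on $(Q,b')$. If $\eps$ is small, then by Steps 2 and 3 the solutions of $\Sigma_{\tau b}(Q)=S$ form a compact subset of $\{(Q,\tau)\in\mathcal Q\times[0,1]\}$. Hence $\Sigma_b$ and $\Sigma_0$ have the same degree over $S$.

By reflection symmetry we have $\Sigma_0(Q)=S(Q,0)$. This extends continuously to $\bar{\mathcal Q}$, and $\ker Q\subset\ker S(Q,0)$. So the matrices $(1-\tau)S(Q,0)+\tau Q$ are singular whenever $Q$ is singular. For $|Q|=1$ their traces are bounded below by a positive constant, thanks to Step 3. Hence, for small $\eps$, this homotopy misses $S$ on $\partial\mathcal Q$, and the degree equals one. We thus find $Q>0$ and $y$ with $b(Q,y)=b$ and $S(Q,y)=S$. The necks are provided by Step 3.
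\end{proof}

\begin{proposition}[matching an oval]\label{prop_match_oval}
Given $\Lambda$, there are $\eta>0$ and $C<\infty$ with the following property. Let $0<r\leq\eta$, and let $u$ be a $\Lambda$-solution on $B_1$ with $\eta$-necks at all scales in $[r,1]$. If $D^2u\geq-r\,\mathrm{id}$ on $B_{2r}$, then there is an ancient oval or a round shrinking sphere with arrival time $-v$, such that
\begin{equation}
\sup_{B_r}|v-u|\leq Cr^{2+\delta}.
\end{equation}
\end{proposition}

\begin{proof}
In this proof $o(1)$ refers to the limit $\eta\to0$. We can assume that $\Lambda\geq\Lambda(n)$, and that $\R^k\times\{0\}$ is an axis at scale $2r$.

We first adjust the center. For $|z|\leq1$, let $p(z)$ and $M(z)$ be the moments of $u_r(\cdot+(0,z))$. Let $\Pi(z)$ be the spectral projection for the $m+1$ largest eigenvalues of $M(z)$, and let $\Pi_0$ be the projection to $\{0\}\times\R^{m+1}$. Then $\Pi(z)=\Pi_0+o(1)$ and $\Pi_0\Pi(z)p(z)=z/m+o(1)$. By Brouwer's theorem this map vanishes at some $z=o(1)$. As $\Pi_0$ is injective on the range of $\Pi(z)$, we get $\Pi(z)p(z)=0$. We move the origin to $(0,rz)$, and rotate $\ker\Pi(z)$ to $\R^k\times\{0\}$. In the new coordinates $u$ has $o(1)$-necks at all scales in $[r,1/2]$, we have $p(u_r)=(b,0)$, and $M(u_r)$ is block diagonal. Its first block $S_0$ satisfies $S_0\geq-r\,\mathrm{id}$, and $|b|+|S_0|=o(1)$.

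If $k\geq1$, we apply Proposition \ref{prop_exist} (ovals with prescribed moments) with $S=S_0+2r\,\mathrm{id}$, and rescale the resulting oval by $r$. If $k=0$, we take the round sphere. After adding a suitable constant, we obtain in both cases a function $v$ that has $o(1)$-necks at all scales $s\geq r$ and satisfies
\begin{equation}
|J(v-u)_r|\leq Cr\qquad\textrm{and}\qquad d(r)=o(1).
\end{equation}
Let $R\leq1/2$ be maximal such that $d\leq\eta_0$ on $[r,R]$. By Theorem \ref{thm_diff} (difference estimate), applied on $B_R$, we have
\begin{equation}\label{oval_decay}
d(s)\leq C_0(s/R)^\delta\big(\eta_0+Cr^{1-\delta}\big)\leq2C_0\eta_0(s/R)^\delta\qquad\textrm{for }s\in[r,R].
\end{equation}

We claim that $R=1/2$ for small $\eta$. Otherwise $d(R)=\eta_0$ along a sequence with $\eta\to0$. Both functions have $o(1)$-necks at scale $R$, and $|v(0)-u(0)|\leq d(r)r^2=o(R^2)$. Hence a subsequence of $(v-u)_R$ converges uniformly on $B_1$ to a function of the form $\cy_{E'}-\cy_E$, whose supremum norm is $\eta_0$. By homogeneity, $d(\theta R)\to\eta_0$ locally uniformly for $\theta\in(0,1]$. Since $d(r)\to0$, this forces $r/R\to0$. But then, for a fixed $\theta$ with $2C_0\theta^\delta<1$, we get a contradiction with \eqref{oval_decay}. This proves the claim.

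The original ball $B_r$ is contained in the ball of radius $2r$ around the new center. So \eqref{oval_decay} with $s=2r$ gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_oval} (approximation by ancient ovals)]
By scaling we can assume that $t=1$. The entropy of a convex hypersurface is bounded by a dimensional constant. Let $\Lambda$ be the constant from Lemma \ref{lem_reg} (regularity), let $\eta$ be the constant from Proposition \ref{prop_match_oval} (matching an oval), and let $[r,R]$ be the interval from Proposition \ref{prop_long} (long neck). By \eqref{long} we can make $r/R$ as small as we like by decreasing $c$.

Hamilton's Harnack inequality says that $\sqrt T$ is concave, see \cite{Ha,BoL}. On $B_{2r}(X)$ we have $T\geq1/2$ and $|Du|\leq(1+2\Lambda)r$. Hence
\begin{equation}
D^2u\geq-\frac{|Du|^2}{2T}\,\mathrm{id}\geq-(1+2\Lambda)^2r^2\,\mathrm{id}\geq-\frac rR\,\mathrm{id}\qquad\textrm{on }B_{2r}(X).
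\end{equation}
We can thus apply Proposition \ref{prop_match_oval} on $B_R(X)$. As in \eqref{final}, and since $a(1/n)\geq\delta_n$, the resulting oval or sphere satisfies
\begin{equation}
\rho^{-2}\sup_{B_\rho(X)}|T-T'|\leq C\Big(\frac r\rho\Big)^2\Big(\frac rR\Big)^{1/n}\leq C\rho^{\delta_n}.
\end{equation}
This concludes the proof.
\end{proof}

\end{document}
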